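\documentclass{elsarticle}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newdefinition{rmk}[equation]{Remark}
\newproof{conventions}{Conventions}

\numberwithin{equation}{section}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\sgn}{sgn}

\title{The torsion exponent of $\pi_n S$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $p$-primary part of the $n$th stable homotopy group of spheres is annihilated by $p^k$ with $k = O(\sqrt{n \log n})$. Burklund had shown that $k = o(n)$, and that $k \le n^{1/2+o(1)}$ would follow from the Hopkins-Smith vanishing conjecture. Our bound is unconditional and holds at every prime. The proof uses the action of the central scalars, both on the Adams-Novikov $E_2$-term and on the classifying space of a torus.
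\end{abstract}

\maketitle

\section{Introduction}

The Adams-Novikov spectral sequence (ANSS)
$$ E_2^{s,t} = \Ext^{s,t}_{BP_*BP}(BP_*, BP_*) \Rightarrow \pi_{t-s}S $$
presents each $p$-primary stable stem as an iterated extension of algebraically defined groups. For $n > 0$, define the \emph{torsion exponent}
$$ \tors(n) := \min\{ k \: : \: p^k \cdot \pi_n S = 0 \}. $$
To bound $\tors(n)$ from above, one must control the orders of the groups $E_2^{s,t}$, and also the hidden extensions between them. The best known lower bound comes from the image of $J$, which gives $\tors(n) \ge \log_p n - O(1)$ for infinitely many $n$.

For a long time all upper bounds were linear in $n$. The vanishing lines of Adams \cite{AdamsPer} and Liulevicius \cite{Liulevicius} give $\tors(n) \le n/(2p-2) + O(1)$. The slope was lowered by Davis and Mahowald at the prime $2$ \cite{DavisMahowald}, by Gonz\'alez at odd primes \cite{Gonzalez}, and again by Burklund \cite[Appendix~B]{BHS}. Burklund then removed the linear term \cite{Burklund}. Writing $g(n)$ for the largest Adams-Novikov filtration of a non-zero element in a stem of degree at most $n$, he proved that
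$$ \tors(n) = O(g(n) + \log n). $$
The nilpotence theorem \cite{DHS} implies that $g(n) = o(n)$, and therefore $\tors(n) = o(n)$.

This argument comes with no rate. Hopkins and Smith conjectured that $g(n) = n^{1/2+o(1)}$ (see \cite[Section~2]{Burklund}), which would give
\begin{equation}\label{eq:prediction}
\tors(n) \le n^{1/2+o(1)}.
\end{equation}
The conjectured upper bound on $g(n)$ is a strong quantitative form of the nilpotence theorem, and it is open. To our knowledge, $\tors(n)$ was not known to be $O(n^{1-\delta})$ for any $\delta > 0$.

A mechanism which limits $p$-torsion is visible in Behrens' analysis of $\pi_*S_{E(2)}$ \cite[Section~4]{Behrens}. Following an idea of Goerss, Henn, Karamanov, and Mahowald, he separates the center $\ZZ_p^\times$ from the rest of the Morava stabilizer group. A central element $\ell$ acts in degree $2u$ as the scalar $\ell^u$. As a result the length of the $v_0$-Bockstein spectral sequence is bounded in terms of $\nu_p(u)$, before anything else has been computed. Burklund bounds the orders of the groups $E_2^{s,t}$ by the same mechanism. Used in this way, the scalars treat one filtration at a time and say nothing about hidden extensions.

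In this paper we apply the scalars to spaces as well as to the $E_2$-term, and prove (\ref{eq:prediction}) in the form
\begin{equation}\label{eq:main}
\tors(n) = O\bigl(\sqrt{n \log n}\bigr)
\end{equation}
for every prime $p$ (Theorem~\ref{thm:main}). We do not show that elements of high filtration vanish. We show instead that they have small order, by factoring a small power of $p$ as
$$ S^{2c} \rightarrow Y \rightarrow S^{2c}, $$
where the ANSS of $Y$ has a vanishing line of small slope. The spectrum $Y$ is a summand of a skeleton of the classifying space of a torus, and the first map is a bottom cell. The second map exists because scalars prime to $p$ act trivially on the $p$-local spherical fibration underlying a line bundle. A vanishing line of slope about $1/D$ costs $O(D \log n)$ factors of $p$, and the filtrations below that line cost $O(n/D + \log n)$ more. Balancing the two gives (\ref{eq:main}).

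Several ingredients are borrowed. Idempotents are used to produce complexes with vanishing lines in the work of Mitchell \cite{Mitchell} and of Hopkins and Smith \cite{HopkinsSmith}. Our $Y$ is a Steinberg summand in the sense of Mitchell and Priddy \cite{MitchellPriddy}; splittings of this kind for tori appear in \cite{Carlisle}. Stable maps $\CP^N \rightarrow S^2$ of small degree were studied by \=Oshima \cite{Oshima}. We include proofs of the statements we need about these objects. The new point is that a bottom cell of $Y$ splits off after multiplication by a power of $p$ whose exponent grows only logarithmically with the dimension of the skeleton. The nilpotence theorem is not used.

In Section~\ref{sec:center} we recall how the center bounds the orders of elements of low filtration. In Section~\ref{sec:free} we review the relation between freeness over subalgebras of the Steenrod algebra and vanishing lines. In Section~\ref{sec:St} we show that the Steinberg summand has the required freeness, and locate its bottom class. In Section~\ref{sec:CP} we use the scalars to construct a class in the stable cohomotopy of $\CP^N$. In Section~\ref{sec:high} we combine these results to bound the orders of elements of high filtration. In Section~\ref{sec:main} we deduce (\ref{eq:main}).

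\begin{conventions}
Throughout, $p$ is an arbitrary fixed prime, spectra are $p$-local, and $S$ is the sphere spectrum. Implied constants may depend on $p$. We write $F^s\pi_*X$ for the Adams-Novikov filtration, and $\nu_p$ for the $p$-adic valuation. Cohomology has coefficients in $\FF_p$ unless otherwise indicated. We set $\ell := p+1$, so that
\begin{equation}\label{eq:ell}
\nu_p(\ell^u - 1) \le \nu_p(u) + 2 \quad \text{for all } u \ge 1.
\end{equation}
\end{conventions}

\section{The action of the center}\label{sec:center}

The results of this section are due to Burklund \cite[Section~2]{Burklund}, who obtains better constants. The first is the global counterpart of the computation of the cohomology of $\ZZ_p^\times$ in \cite[Section~4]{Behrens}.

\begin{lem}\label{lem:E2}
The group $E_2^{s,2u}$ is annihilated by $\ell^u - 1$.
\end{lem}

\begin{proof}
The $E_2$-term is the cohomology of the cosimplicial group $\pi_*(MU_{(p)}^{\wedge \bullet+1})$. Let $\psi$ be the ring endomorphism of $MU_{(p)}$ corresponding to the complex orientation $[\ell](x)/\ell$. It carries the formal group law $F(x,y)$ to $\ell^{-1}F(\ell x, \ell y)$, so it acts on $\pi_{2u}MU_{(p)}$ by $\ell^u$. The groups $\pi_*(MU_{(p)}^{\wedge s+1})$ are torsion-free, and rationally they are tensor powers of $\pi_*MU \otimes \QQ$. Hence $\psi^{\wedge s+1}$ also acts by $\ell^u$ in degree $2u$.

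On the other hand, any two ring maps $E \rightarrow E'$ induce homotopic maps $\pi_*(E^{\wedge \bullet+1}) \rightarrow \pi_*((E')^{\wedge \bullet+1})$. The homotopy applies the first map to an initial set of factors and the second map to the others, and multiplies the two factors at the boundary. Thus $\psi$ induces the identity on the $E_2$-term.
\end{proof}

\begin{prop}\label{prop:low}
For integers $0 \le s \le n$ with $n \ge 1$, the group $\pi_nS/F^{s+1}\pi_nS$ is annihilated by $p^k$ for some
$$ k \le \tfrac{3}{2}s + \log_p n + 3. $$
\end{prop}

\begin{proof}
This group has a filtration whose quotients are subquotients of $E_2^{j,n+j}$ for $1 \le j \le s$. These vanish unless $n+j = 2u$ is even. The values of $u$ which occur are $h$ consecutive integers in $[1,n]$, where $h \le s/2+1$. At most $h/p^i + 1$ of them are divisible by $p^i$, and none is if $p^i > n$. Therefore $\sum_u \nu_p(u) \le h + \log_p n$. By Lemma~\ref{lem:E2} and (\ref{eq:ell}), we may take
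$$ k = \sum_u (\nu_p(u)+2) \le 3h + \log_p n. \qedhere $$
\end{proof}

\section{$P(m-2)$-free modules}\label{sec:free}

Let $P$ be the algebra of reduced powers, with dual
$$ P_* = \FF_p[\xi_1, \xi_2, \ldots], \qquad |\xi_j| = 2(p^j-1). $$
It acts on the cohomology of any spectrum whose cohomology is concentrated in even degrees. At $p = 2$ we interpret $P^i$ as $\mr{Sq}^{2i}$, so that $P$ is the Steenrod algebra with its degrees doubled.

Let $P(h)$ be the sub-Hopf algebra generated by $P^1, P^p, \ldots, P^{p^h}$. Let $P^i_j$ be the Milnor basis element dual to $\xi_j^{p^i}$. It lies in $P(h)$ exactly when $i + j \le h+1$, and $(P^i_j)^p = 0$ when $i < j$. We need the following criterion, due at $p = 2$ to Adams and Margolis \cite{AdamsMargolis}. For all primes see \cite{MillerWilkerson} and \cite[Chapter~19]{Margolis}.

\begin{thm}\label{thm:AM}
A bounded below graded $P(h)$-module is free if and only if it is free over $\FF_p[P^i_j]/((P^i_j)^p)$ for every $P^i_j \in P(h)$ with $i < j$.
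\end{thm}

For $m \ge 2$ we shall use the notation
$$ D_m := 2(p-1)p^{m-1}. $$
This is the degree of $P^{p^{m-1}}$, so $P$ and $P(m-2)$ agree in degrees less than $D_m$. The next lemma is standard, and goes back to the argument of \cite{AdamsPer}.

\begin{lem}\label{lem:Pline}
Let $M$ be a $P$-module which is free over $P(m-2)$ and vanishes in degrees less than $a$. Then
$$ \Ext_P^{s,t}(M, \FF_p) = 0 \quad \text{for } t < a + sD_m. $$
\end{lem}

\begin{proof}
The case $s = 0$ is clear. Consider the exact sequence
$$ 0 \rightarrow M' \rightarrow P \otimes_{P(m-2)} M \rightarrow M \rightarrow 0. $$
The middle term is free over $P$, and hence over $P(m-2)$. The sequence splits over $P(m-2)$, so $M'$ is projective and bounded below, and therefore free over $P(m-2)$. It vanishes in degrees less than $a + D_m$. For $s \ge 1$ the group $\Ext^{s,t}_P(M,\FF_p)$ is a quotient of $\Ext^{s-1,t}_P(M',\FF_p)$, and we conclude by induction.
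\end{proof}

We shall apply this to a skeleton, whose cohomology is free only in a range.

\begin{prop}\label{prop:line}
Let $Y$ be a retract of the $p$-completion of a finite spectrum with cells in even dimensions. Suppose that
$$ H^*Y \cong M/M^{>2N}, $$
where $M$ is a $P$-module which is free over $P(m-2)$ and vanishes in degrees less than $2c$. If $c + n \le N$, then
$$ F^s\pi_{2c+n}Y = 0 \quad \text{for } s > \frac{n}{D_m - 1}. $$
\end{prop}

\begin{proof}
The module $M^{>2N}$ contributes nothing to $\Ext_P^{*,t}$ for $t \le 2N$. Lemma~\ref{lem:Pline} therefore shows that $\Ext_P^{j,t}(H^*Y, \FF_p) = 0$ whenever
\begin{equation}\label{eq:region}
t \le 2N \quad \text{and} \quad t < 2c + jD_m.
\end{equation}

We claim that the $E_2$-term $E_2^{j,t}(Y)$ of the ANSS of $Y$ vanishes in the same region. The module $BP_*Y$ is free of finite rank over $BP_* \otimes \ZZ_p$. Filter its cobar complex by the powers of $(p, v_1, v_2, \ldots)$, as in the algebraic Novikov spectral sequence \cite[Section~4.4]{Green}. In each bidegree the cobar complex is a finitely generated $\ZZ_p$-module, so the filtration is complete. The associated graded is the cobar complex of the $P_*$-comodule
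$$ \FF_p[q_0, q_1, \ldots] \otimes H_*Y, \qquad |q_i| = 2(p^i-1). $$
Filtering the first factor by degree, we see that this comodule is built from non-negative suspensions of $H_*Y$. The region (\ref{eq:region}) is closed under decreasing $t$, so the claim follows.

The ANSS of $Y$ is a summand of the ANSS of a finite spectrum tensored with $\ZZ_p$. It converges, and the filtration on each homotopy group is finite. Suppose that a non-zero element of $\pi_{2c+n}Y$ has filtration exactly $j$. Then $E_2^{j,t}(Y) \ne 0$ for $t = 2c+n+j$. The normalized cobar complex vanishes for $t < 2c+2j$, so $j \le n$, and hence $t \le 2c + 2n \le 2N$. Since $(j,t)$ does not satisfy (\ref{eq:region}), we have $n + j \ge jD_m$.
\end{proof}

\section{The Steinberg summand of $H^*BT^{m+1}$}\label{sec:St}

Fix $m \ge 2$, and let
$$ R := H^*BT^{m+1} = \FF_p[x_1, \ldots, x_{m+1}], \qquad |x_i| = 2. $$
The group $G := GL_{m+1}(\FF_p)$ acts on $R$ by linear substitutions, and this action commutes with that of $P$. Let $V_r$ be the span of $x_1, \ldots, x_r$. Let $B < G$ be the stabilizer of the flag $(V_r)$, let $U < B$ be its unipotent subgroup, and let $W < G$ be the group of permutations of the variables. The index $[G:U]$ is prime to $p$. By Steinberg \cite{Steinberg}, the element
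$$ e := \frac{1}{[G:U]} \Bigl( \sum_{w \in W} \sgn(w)\, w \Bigr) \Bigl( \sum_{\beta \in B} \beta \Bigr) \in \FF_p[G] $$
is idempotent. Thus $eR$ is a summand of the $P$-module $R$.

The structure of such summands is described much more precisely in \cite{MitchellPriddy} and \cite{Mitchell}. The two facts we need both follow from an identity for power sums. We shall use the notation
$$ \Delta_r := \prod_{0 \ne v \in V_r} v, \qquad b_m := \sum_{r=0}^m (p^r-1). $$
Note that $b_m < 2p^m$.

\begin{lem}\label{lem:sums}
For $1 \le r \le m$ and an indeterminate $x$, we have
$$ \sum_{v \in V_r} (x+v)^k =
\begin{cases}
0, & 0 \le k < p^r-1, \\
\Delta_r, & k = p^r-1.
\end{cases} $$
\end{lem}

\begin{proof}
The polynomial $\phi(z) = \prod_{v \in V_r}(z-v)$ is additive, so its derivative is the constant $\Delta_r$. Expanding in powers of $z^{-1}$ gives
$$ \frac{\Delta_r}{\phi(z)} = \sum_{v \in V_r} \frac{1}{z-v} = \sum_{k \ge 0} z^{-k-1} \sum_{v \in V_r} v^k. $$
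The left side has leading term $\Delta_r z^{-p^r}$. This proves the lemma for $x = 0$, and the general case follows from the binomial theorem.
\end{proof}

\begin{prop}\label{prop:free}
The module $eR$ is free over $P(m-2)$.
\end{prop}

\begin{proof}
We check the criterion of Theorem~\ref{thm:AM}. Fix $0 \le i < j$ with $i + j \le m-1$, and put
$$ Q := p^{i+1}, \qquad \delta := p^j - 1. $$
Since $i < j$, the algebra $\FF_p[\xi_j]/(\xi_j^Q)$ is a quotient Hopf algebra of $P_*$, in which $\xi_j$ is primitive. Its dual $\Gamma \subset P$ is a truncated divided power algebra, with basis $\gamma_r$ for $0 \le r < Q$. We have $\gamma_{p^i} = P^i_j$, and $\Gamma$ is free over $\FF_p[P^i_j]/((P^i_j)^p)$. It therefore suffices to show that $eR$ is projective over $\Gamma$.

Write $x = x_{m+1}$. The action of $\Gamma$ on $\FF_p[x]$ is given by
$$ \gamma_r x^k = \binom{k}{r} x^{k+r\delta}. $$
Because $\delta \equiv -1 \pmod Q$, the integers are partitioned into strings
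$$ k_0, \ k_0 + \delta, \ \ldots, \ k_0 + (Q-1)\delta, \qquad k_0 \equiv -1 \pmod Q, $$
whose terms have residues $Q-1, Q-2, \ldots, 0$ modulo $Q$. By Lucas' theorem, $\binom{k}{r} \equiv 0 \pmod p$ if $r < Q$ exceeds the residue of $k$. So the monomials $x^k$, with $k \ge 0$ in a given string, span a $\Gamma$-submodule. If $k_0 \ge 0$ this submodule is free on $x^{k_0}$, since $\binom{k_0}{r} \equiv (-1)^r \pmod p$. If $k_0 < 0$ then every exponent in the string is less than $(Q-1)\delta < p^m - 1$. We obtain a decomposition of $\Gamma$-modules
$$ \FF_p[x] = C \oplus C', $$
where $C$ is free and $C'$ is spanned by monomials $x^k$ with $k < p^m-1$.

Let $R' = \FF_p[x_1, \ldots, x_m]$. Then $R = (R' \otimes C) \oplus (R' \otimes C')$, and the first summand is free over the Hopf algebra $\Gamma$. The substitutions $x \mapsto x + v$ for $v \in V_m$, which fix the other variables, form a subgroup of $B$. Let $\sigma \in \FF_p[G]$ be the sum of its elements. The operator $\sigma$ is $R'$-linear, so it annihilates $R' \otimes C'$ by Lemma~\ref{lem:sums}. Hence $\sigma : R \rightarrow R$ factors through the projection to $R' \otimes C$.

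Decomposing $B$ into cosets, we may write $e = e'\sigma$ with $e' \in \FF_p[G]$. It follows that $e : R \rightarrow R$ factors through a free $\Gamma$-module. As $e$ is idempotent, $eR$ is a retract of this free module.
\end{proof}

\begin{prop}\label{prop:bottom}
The module $eR$ is non-zero in degree $2b_m$.
\end{prop}

\begin{proof}
Consider the monomial
$$ f := \prod_{r=0}^m x_{r+1}^{p^r-1} $$
of degree $2b_m$. It is fixed by the diagonal matrices. An element of $U$ is given by independent choices of substitutions $x_{r+1} \mapsto x_{r+1} + v_r$ with $v_r \in V_r$. Lemma~\ref{lem:sums} therefore gives
$$ \sum_{\beta \in B} \beta f = (p-1)^{m+1} f_m, \qquad f_m := \Delta_1 \Delta_2 \cdots \Delta_m. $$
We must show that $\sum_w \sgn(w)\, w f_m \ne 0$. Let
$$ \mu := x_1^{p^m-1} x_2^{p^{m-1}-1} \cdots x_m^{p-1} x_{m+1}^0. $$
Its exponents are distinct. It is enough to show that $\mu$ occurs in $f_m$, and that no other permutation of $\mu$ does.

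We prove this for all $m \ge 0$ by induction, starting from $f_0 = 1$. For $j \le r$, the degree of $\Delta_r$ in $x_j$ is $p^r - p^{r-1}$. So the degree of $f_m$ in $x_j$ is $p^m - p^{j-1}$, and only $x_1$ can occur with the exponent $p^m-1$. The coefficient of the top power of $x_1$ in $\Delta_r$ is a non-zero scalar times the product of the non-zero linear forms in $x_2, \ldots, x_r$. The coefficient of $x_1^{p^m-1}$ in $f_m$ is therefore a non-zero scalar times $f_{m-1}(x_2, \ldots, x_{m+1})$, to which the inductive hypothesis applies.
\end{proof}

\section{$\pi^2(\CP^N)$}\label{sec:CP}

Let $\lambda$ be the canonical line bundle over $\CP^N$, and let $x = c_1(\lambda)$. Obstruction theory shows that some multiple of $x$ comes from stable cohomotopy. The multiple it provides involves the orders of the stems in dimensions up to $2N$, which we are trying to bound. The scalars give a much better estimate; compare \cite{Oshima}.

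For $N \ge 1$ we shall use the notation
$$ a(N) := \lfloor \log_p N \rfloor + 2. $$

\begin{lem}\label{lem:J}
The spherical fibration underlying the line bundle $\lambda^{\otimes p^{a(N)}}$ over $\CP^N$ is $p$-locally stably trivial.
\end{lem}

\begin{proof}
Consider the homomorphism
$$ J : \widetilde{K}^0(\CP^N) \rightarrow [\CP^N, BGL_1(S)]. $$
Since $\CP^N$ is finite and simply connected, and $S$ is $p$-local, the target is a finite abelian $p$-group. Thus $J$ extends to
$$ \widetilde{K} := \widetilde{K}^0(\CP^N) \otimes \ZZ_{(p)} = (y) \subset \ZZ_{(p)}[y]/(y^{N+1}), \qquad y = \lambda - 1. $$
For any line bundle $\eta$, the fiberwise $\ell$th power map $S^\eta \rightarrow S^{\eta^{\otimes \ell}}$ has degree $\ell$ on each fiber, and so is a $p$-local equivalence. (This is the elementary case of the Adams conjecture \cite{AdamsJ}.) The classes $\lambda^i - 1$ span $\widetilde{K}$, so $J \circ \psi^\ell = J$. It therefore suffices to show that $\lambda^{p^{a(N)}} - 1$ lies in the image of $\psi^\ell - 1$ on $\widetilde{K}$.

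Put
$$ z := p^{a(N)} \log(1+y) = p^{a(N)} \sum_{i=1}^N (-1)^{i-1} \frac{y^i}{i}. $$
Then $z \in p^2\widetilde{K}$, and $\psi^\ell z^i = \ell^i z^i$. In $\widetilde{K} \otimes \QQ$ we have
$$ \lambda^{p^{a(N)}} - 1 = \sum_{i=1}^N \frac{z^i}{i!} = (\psi^\ell - 1) \sum_{i=1}^N \frac{z^i}{i!\,(\ell^i-1)}. $$
Now $\nu_p(i!) \le i-1$, and (\ref{eq:ell}) gives $\nu_p(\ell^i-1) \le i+1$. Since $z^i \in p^{2i}\widetilde{K}$, every term of the last sum lies in $\widetilde{K}$.
\end{proof}

\begin{prop}\label{prop:u}
There is a $p$-local stable cohomotopy class
$$ u : \Sigma^\infty \CP^N_+ \rightarrow S^2 $$
whose Hurewicz image in $H^2(\CP^N; \ZZ_{(p)})$ is $p^{a(N)}x$.
\end{prop}

\begin{proof}
Let $\eta = \lambda^{\otimes p^{a(N)}}$. By Lemma~\ref{lem:J} there is a map from the Thom spectrum $(\CP^N)^\eta$ to $S^2$ which is an equivalence on a fiber. After multiplying it by a unit of $\ZZ_{(p)}$, we may assume that it represents the Thom class in $\ZZ_{(p)}$-cohomology. Let $u$ be its composite with the zero section. The Hurewicz image of $u$ is the Euler class $c_1(\eta) = p^{a(N)}x$.
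\end{proof}

\section{$F^s\pi_nS$}\label{sec:high}

Fix $m \ge 2$ and $N \ge b_m$. Let $X$ be the $2N$-skeleton of $BT^{m+1} = (\CP^\infty)^{m+1}$ in the product cell structure. Then
$$ X \subset (\CP^N)^{m+1}, \qquad H^*X = R/R^{>2N}. $$

\begin{lem}\label{lem:Y}
The $p$-completion of $\Sigma^\infty X_+$ has a retract $Y$ with
$$ H^*Y \cong eR/(eR)^{>2N}. $$
\end{lem}

\begin{proof}
Lift each element of $G$ to an integer matrix. This gives a self-map of $BT^{m+1}$ inducing the given substitution on $R$, and by cellular approximation a self-map of $X$. An integral linear combination of these maps is a stable self-map $\epsilon$ of $X_+$ which induces $e$ on $H^*X$.

The ring $[\Sigma^\infty X_+, \Sigma^\infty X_+] \otimes \ZZ_p$ is finitely generated as a $\ZZ_p$-module. In each of its finite quotients the sequence $\epsilon^{k!}$ is eventually constant and idempotent. The sequence therefore converges to an idempotent, which again induces $e$. Let $Y$ be the corresponding retract.
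\end{proof}

Let $2c$ be the lowest degree in which $eR$ is non-zero. By Proposition~\ref{prop:bottom} we have $c \le b_m \le N$.

\begin{prop}\label{prop:factor}
There are maps of $p$-complete spectra
$$ S^{2c} \xrightarrow{\ \iota\ } Y \xrightarrow{\ \rho\ } S^{2c} $$
whose composite has degree $p^{c \cdot a(N)}$ times a unit of $\ZZ_p$.
\end{prop}

\begin{proof}
The integral homology of $Y$ is a summand of $H_*(X; \ZZ_p)$. So it is free over $\ZZ_p$, and it begins in degree $2c$. By the Hurewicz theorem there is a map $\iota : S^{2c} \rightarrow Y$ which is non-zero in mod $p$ homology. Its Hurewicz image remains non-zero mod $p$ in $H_{2c}(X; \ZZ_p)$. Hence some monomial
$$ x^\alpha = x_1^{\alpha_1} \cdots x_{m+1}^{\alpha_{m+1}}, \qquad \sum_i \alpha_i = c, $$
takes a unit value on it.

Let $u_i \in \pi^2(X_+)$ be the pullback of the class $u$ of Proposition~\ref{prop:u} along the $i$th projection $X \rightarrow \CP^N$. The product
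$$ u_1^{\alpha_1} \cdots u_{m+1}^{\alpha_{m+1}} : \Sigma^\infty X_+ \rightarrow S^{2c} $$
in the stable cohomotopy ring of $X$ has Hurewicz image $p^{c \cdot a(N)} x^\alpha$. Let $\rho$ be the restriction of its $p$-completion to $Y$.
\end{proof}

We can now bound the order of an element of high filtration, independently of the number of filtrations which lie above it.

\begin{thm}\label{thm:high}
Let $m \ge 2$ and $n \ge 1$. If $s > n/(D_m-1)$, then $F^s\pi_nS$ is annihilated by $p^k$, where
$$ k = b_m \bigl( \lfloor \log_p (n + b_m) \rfloor + 2 \bigr). $$
\end{thm}

\begin{proof}
Take $N = n + b_m$, so that $c + n \le N$. The group $\pi_nS$ is finite, and is unchanged by $p$-completion. Let $\theta \in F^s\pi_nS$. By naturality of the filtration,
$$ \iota \circ \theta \in F^s\pi_{2c+n}Y. $$
Proposition~\ref{prop:free} and Lemma~\ref{lem:Y} show that $Y$ satisfies the hypotheses of Proposition~\ref{prop:line} with $M = eR$. This group is therefore zero. Composing with $\rho$, we find that $p^{c \cdot a(N)}\theta = 0$. Finally, $c \cdot a(N) \le b_m \cdot a(N) = k$.
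\end{proof}

\section{The exponent of $\pi_nS$}\label{sec:main}

\begin{thm}\label{thm:main}
For every prime $p$, and all $n \ge 1$ and $m \ge 2$, we have
\begin{equation}\label{eq:explicit}
\tors(n) \le \frac{3n}{p^m} + 2p^m \bigl( \log_p(n + 2p^m) + 2 \bigr) + \log_p n + 3.
\end{equation}
In particular,
$$ \tors(n) = O\bigl(\sqrt{n \log n}\bigr). $$
\end{thm}

\begin{proof}
Let $s = \lfloor n/(D_m-1) \rfloor$. Since $D_m \ge p^m \ge 4$, we have $s \le 2n/p^m \le n$. Consider the exact sequence
$$ 0 \rightarrow F^{s+1}\pi_nS \rightarrow \pi_nS \rightarrow \pi_nS/F^{s+1}\pi_nS \rightarrow 0. $$
Apply Theorem~\ref{thm:high} to the subgroup and Proposition~\ref{prop:low} to the quotient. Adding the two bounds, and using $b_m < 2p^m$, gives (\ref{eq:explicit}).

For large $n$, choose $m \ge 2$ so that
$$ \sqrt{n/\log_p n} \le p^m < p\sqrt{n/\log_p n}. $$
The right side of (\ref{eq:explicit}) is then at most $(2p + 3 + o(1))\sqrt{n \log_p n}$.
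\end{proof}

\begin{cor}
If $Z$ is a finite $p$-local spectrum, then the torsion subgroup of $\pi_nZ$ is annihilated by $p^k$ with $k = O(\sqrt{n \log n})$, where the implied constant depends on $Z$.
\end{cor}

\begin{proof}
Suppose that $n$ exceeds the dimension of $Z$. Then $\pi_nZ$ has a filtration with one quotient for each cell, and the quotient belonging to a $d$-cell is a subquotient of $\pi_{n-d}S$.
\end{proof}

\begin{rmk}
Theorem~\ref{thm:main} establishes the consequence (\ref{eq:prediction}) of the Hopkins-Smith vanishing conjecture, but not the conjecture itself. The composite of Proposition~\ref{prop:factor} is not an equivalence, so we obtain no bound on $g(n)$. Nor does the theorem determine the true growth of $\tors(n)$, for which the best known lower bound remains logarithmic.
\end{rmk}

\end{document}
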